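# A short proof that three-dimensional Ricci flow has finitely many surgeries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bamler proved that a three-dimensional Ricci flow with sufficiently precise surgery has only finitely many surgeries and has curvature $O(1/t)$. We give a much shorter proof of the full theorem. If it fails, the universal cover contains a short geodesic loop with comparatively large filling area. We follow this one loop backward in time. Its filling area controls the curvature near it, so it stays short, and Hamilton's area inequality then makes its filling area larger than the topology allows. Torus bundles are treated separately.

## 1. Introduction

We use the definition of Ricci flow with surgery in [BA, §2], which includes the standard constructions.

**Theorem (Bamler [B0, Theorem 1.1]).** *For every surgery model there is a continuous function $\delta:[0,\infty)\to(0,1)$ with the following property. Every three-dimensional Ricci flow with surgery that has normalized initial conditions and $\delta(t)$-precise cutoff has only finitely many surgeries. Moreover, there are $T,C<\infty$ such that $|\mathrm{Rm}|<C/t$ for all $t\ge T$.*

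Perelman conjectured the finiteness of surgeries. The curvature bound was proved under symmetry assumptions by Lott and Šešum [LS]. The only general proof I know is Bamler's series [B0, BA–BD], of about 300 pages, and recent work such as [Lo] takes it as an input. That series also describes the late-time geometry, which we do not discuss.

**What is new.** The proof below uses Perelman's estimates, geometrization, and the results stated in §2. It quotes none of the new results of [BA–BD]. There are four main simplifications.

1. In [BD] the thin part is decomposed using collapsing theory, a family of solid tori is found at each time, and these families are compared across times. We follow one loop based at one point (§7).
2. The localized curvature estimates of [BA] and the analysis of collars in [BD] are replaced by one estimate in terms of filling area (Proposition 5.3).
3. The area bound for 2-complexes, proved in [BB] through a regularity theory for perturbed minimizers, follows from curve shortening on the edges (Proposition 3.2).
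4. The combinatorial construction of [BC] is replaced by averaging over large spheres (Lemma 6.1).

Several ideas are Bamler's: working in the universal cover, Lemma 4.1, extracting compressing disks from a 2-complex of area $O(t)$, playing them against Hamilton's inequality [Ha], and using self-covers of torus bundles. The curve shortening estimates are Perelman's [Pe3].

## 2. Setup and quoted results

### 2.1 Reduction

Take $\delta$ so small that Perelman's results below hold and the surgery scale tends to zero as $t\to\infty$. Surgery times are discrete and every flow extends to $[0,\infty)$, so only large times matter.

By the prime decomposition and finite extinction [Pe3; MT, Ch. 18], after some time all surgeries are trivial. Each component is then either a 3-sphere, which becomes extinct, or irreducible and aspherical. As in [BD], splitting off a 3-sphere counts as trivial. We follow one aspherical component $M$, with universal cover $\tilde M$ and fundamental group $\Gamma$.

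A trivial surgery at time $t$ replaces balls by balls. As $t'\uparrow t$ there are $(1+o(1))$-Lipschitz maps $(M,g(t'))\to(M,g(t))$ equal to the identity outside these balls; this is part of the definition of precise cutoff. Hence *the least areas considered below can only jump down at surgery times.*

Let $|\mathrm{Rm}|$ be the largest absolute value of a sectional curvature. Write $\tilde x$ for a lift of $x$, and $\tilde B(x,t,a)$ for the ball about $\tilde x$ in $\tilde M$. Define
$$r(x,t)=\sup\{a\le\sqrt t:\ |\mathrm{Rm}|\le a^{-2}\text{ on }B(x,t,a),\ \mathrm{inj}_{\tilde M}(\tilde x)\ge a\},\qquad \hat r=r/\sqrt t,$$
$$\rho(x,t)=\sup\{a\le\sqrt t:\ \sec\ge-a^{-2}\text{ on }B(x,t,a)\}.$$
At each time $r$ is continuous and $\rho$ is 1-Lipschitz. We will prove
$$\liminf_{t\to\infty}\ \min_M\hat r(\cdot,t)>0.\tag{1}$$
This gives the curvature bound on $M$. Since $r<1$ on late surgery caps, it also shows that surgeries on $M$ stop. Once they have stopped on all aspherical components, the remaining spheres die out. So (1) implies the Theorem.

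### 2.2 Perelman's estimates

**(P1)** We have $R\ge-3/(2t)$. Along any sequence of points with $t|\mathrm{Rm}|\to\infty$, we have $\sec\ge-o(|\mathrm{Rm}|)$.

**(P2)** There is $c>0$, and for every $D$ there is $K$, such that the following holds when $t$ is large and $r=r(x,t)\ge1$. The region $B(x,t,cr)\times[t-c^2r^2,t]$ is free of surgeries and has $|\mathrm{Rm}|\le(cr)^{-2}$. Every point of $\tilde B(x,t,Dr)$ with $|\mathrm{Rm}|\ge Kr^{-2}$ has a canonical neighborhood, that is, an $\varepsilon$-neck or a cap ending in one.

**(P3)** For every $v>0$ there is $w>0$ such that, for large $t$, $\operatorname{vol}\tilde B(x,t,\rho)\ge v\rho^3$ implies $\hat r(x,t)\ge w$.

**(P4)** Suppose $t_i\to\infty$, and both $r$ and $\mathrm{inj}_M$ are at least $c\sqrt{t_i}$ at $(x_i,t_i)$. Then $(M,t_i^{-1}g(t_i),x_i)$ subconverges to a complete finite-volume manifold of curvature $-1/4$, whose compact cores embed $\pi_1$-injectively in $M$. In particular $\hat r(x_i,t_i)\to1$.

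Statement (P1) is Hamilton–Ivey pinching. The others are [Pe2, 6.3(b), 6.8, 7.2, 7.3]. See [KL, §§81–91] for details, and [BA, §3] for a review in the language of precise cutoff.

Perelman states (P2) and (P3) on $M$ rather than $\tilde M$, but his constants and time thresholds do not depend on the flow. Every finite cover of $M$ extends to a finite cover of the flow satisfying the same hypotheses. Since $\Gamma$ is residual finite by [He] and geometrization, every ball in $\tilde M$ embeds in a finite cover. So the statements pass to $\tilde M$.

We also use Shi's derivative estimates and the following consequence of [CGT]. If curvature is bounded on a definite neighborhood of a path of bounded length, then a lower bound for the injectivity radius passes from one end of the path to the other.

### 2.3 Geometry and topology

**(G)** (Guth [Gu, Corollary 3].) There is a universal $c_G>0$ such that, for every metric on $M$ and every $a>0$, some ball of radius $a$ in $\tilde M$ has volume at least $c_Ga^3$.

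**(B)** (Gromov's $\mu$-bubbles; see [CL, §3].) Let $X$ be a compact orientable Riemannian 3-manifold with $\partial X=\partial_-\sqcup\partial_+$, both nonempty. Let $h$ be smooth in the interior, tend to $\pm\infty$ at $\partial_\pm$, and satisfy $R+h^2-2|\nabla h|>0$. Then finitely many disjoint embedded spheres separate $\partial_-$ from $\partial_+$.

**(MY)** (Meeks–Yau [MY].) In a solid torus with convex boundary, among disks whose boundary is an essential loop in the boundary torus, there is one of least area. It is embedded and meets the boundary orthogonally.

**(T)** (See [Hat].) The group $\Gamma$ is torsion free and not virtually cyclic. A compressible embedded torus bounds a solid torus or lies in a ball. So if it contains a loop that is noncontractible in $M$, it bounds a $\pi_1$-injective solid torus. The complement of a solid torus carries all of $\Gamma$, and it is neither a solid torus nor a twisted interval bundle over the Klein bottle.

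**(K)** Suppose $M$ is not finitely covered by a torus bundle, and fix any metric on it.

- (a) $\tilde M$ is bilipschitz homeomorphic to the universal cover of a closed nonpositively curved 3-manifold.
- (b) There is $\tau>0$ with $d(\tilde x,\sigma^n\tilde x)\ge\tau|n|$ for all $\tilde x$, $n$ and $\sigma\in\Gamma\setminus\{1\}$.

Both statements can be checked on a finite cover. Given geometrization, (a) is the theorem of Kapovich and Leeb [KaL, Theorem 1.1], whose homeomorphism respects the torus decomposition.

For (b), by subadditivity it suffices to bound $\lim d(\tilde x,\sigma^n\tilde x)/n$ from below. If $M$ is hyperbolic or has a hyperbolic piece, it carries a nonpositively curved metric [Le], for which the limit is the length of a closed geodesic. Otherwise a finite cover is a circle bundle over a hyperbolic surface, or a graph manifold with product pieces. In the first case $\sigma$ projects nontrivially to the surface group or is a power of the fiber, which is undistorted. In the second case $\sigma$ translates an axis of the tree dual to the tori, or is conjugate into the group $(\text{free})\times\mathbb Z$ of a piece. That group is undistorted, because the homeomorphism in (a) takes lifted pieces to convex sets.

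### 2.4 Good points

Fix a sufficiently small universal $v>0$, and let $w_0$ be given by (P3). Call a point *good* if $\hat r\ge w_0$.

*At every large time there is a good point.* Indeed, a ball of radius $1/2$ for $\rho^{-2}g$ lies in the corresponding $\tilde B(x,t,\rho)$, and $\rho$ varies on it by a bounded factor. Without good points all these balls would have volume at most $Cv$. This contradicts (G) for a smooth approximation of $\rho^{-2}g$.

Below we pass to subsequences freely and often drop the index $i$. A statement proved for all sequences of a given kind holds uniformly. We write $a\asymp b$ if $a=O(b)$ and $b=O(a)$.

## 3. Areas under the flow

**Lemma 3.1** (after Hamilton and Perelman). *On a time interval without surgeries, let $c_t$ be a smooth family of piecewise smooth Jordan curves in $\tilde M\times\mathbb R^m$. Let $k$ be the curvature vector and $\theta_j<\pi$ the exterior angles, and suppose the $\mathbb R^m$-coordinate satisfies $|z|\le\epsilon$. The least area $A(t)$ of a disk spanning $c_t$ satisfies, in the integrated sense,*
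$$A'\le\frac{3A}{4t}-2\pi+\sum_j\theta_j+\int_{c_t}|(\partial_tc)^\perp-k|+C\epsilon\,\mathrm{length}(c_t)\max|\mathrm{Rm}|.$$

*Proof.* Suppose first that there are no corners. A minimizing disk $\Delta$ exists and is smooth up to the boundary, with finitely many branch points [Mo, HH]. Let $\nu$ be its outer conormal. Move it by a vector field extending $\partial_tc$. Its area changes at the rate
$$-\int_\Delta\mathrm{tr}_\Delta\mathrm{Ric}+\int_{c_t}\langle\partial_tc,\nu\rangle.$$

On planes tangent to $\tilde M$ we have $\mathrm{tr}_\Delta\mathrm{Ric}=R/2+\sec(T\Delta)$. On a general plane this holds up to an error $C|\mathrm{Rm}||\nabla^\Delta z|^2$, as one sees in an orthonormal basis whose projections to $T\tilde M$ are orthogonal. Since $z$ is harmonic on $\Delta$,
$$\int_\Delta|\nabla^\Delta z|^2=\int_{c_t}z\cdot\partial_\nu z\le\epsilon\,\mathrm{length}(c_t).$$
The Gauss equation and Gauss–Bonnet give $\int_\Delta\sec\ge2\pi+\int_{c_t}\langle k,\nu\rangle$, since branch points contribute with the favorable sign. Now use $R\ge-3/(2t)$.

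In general, mollify the parametrization near each corner. The rounded arcs have length tending to zero, bounded velocity $\partial_tc$, and total curvature tending to $\theta_j$. The least areas converge, so the integrated inequality passes to the limit. ∎

**Proposition 3.2.** *Let $V$ be a finite simplicial 2-complex with $F\ge1$ faces. For all large $t$, a given homotopy class of maps $V\to M$ contains a piecewise smooth map of $g(t)$-area at most $13Ft$.*

*Proof.* Let $\mathcal A(t)$ be the infimum of the areas. It suffices to show that $t^{-3/4}\mathcal A-4\pi Ft^{1/4}$ is nonincreasing. By §2.1 we may work on an interval $[a,b]$ without surgeries.

Take a piecewise smooth $f$ in the class. Without changing its area, we may assume it is constant near the vertices. Embed $V$ linearly in the $\epsilon$-ball of some $\mathbb R^m$. On each edge, with Euclidean arclength $z$, solve
$$\partial_tf=\frac{\nabla_zf_z}{1+|f_z|^2},$$
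starting at time $a$ and keeping the endpoints fixed. Up to reparametrization, the graph moves by curve shortening flow in $M\times\mathbb R^m$.

The solution exists on all of $[a,b]$, by Perelman's ramp argument. Let $s$ be arclength on the graph, $\kappa=|k|$, and $u=\partial_sz>0$. Under the normal motion [Pe3; MT, Ch. 19, with its correction],
$$u_t=u_{ss}+(\kappa^2+\mathrm{Ric}(\partial_s,\partial_s))u,\qquad \kappa_t\le\kappa_{ss}+\kappa^3+C(\kappa+1).$$
At the fixed endpoints $k=0$, and hence $u_s=\langle k,\partial_z\rangle=0$. The maximum principle therefore bounds $1/u$, and then $\kappa/u$. Thus $f_z$ and $\nabla_zf_z$ stay bounded, and Schauder estimates continue the solution.

The lengths of the graphs grow at most exponentially, so they are bounded independently of $\epsilon\le1$. The graph over the boundary of a face lifts to a Jordan curve with three corners and no cusps, because it projects onto a Euclidean triangle. Lemma 3.1 gives
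$$A'\le\frac{3A}{4t}+\pi+O(\epsilon)$$
for each face.

At time $b$, fill these curves by almost minimizing disks and project to $M$. The resulting map is homotopic to $f$, since $\pi_2M=0$. At time $a$, the area of the graph of $f$ tends to the area of $f$ as $\epsilon\to0$. Sum over the faces and let $\epsilon\to0$. ∎

## 4. Limits of the universal cover

**Lemma 4.1.** *Suppose $1+\mathrm{inj}_M(x_i,t_i)=o(r_i)$, where $r_i=r(x_i,t_i)$. Then $(\tilde M,r_i^{-2}g(t_i),\tilde x_i)$ subconverges smoothly to a complete manifold $N$. At points within distance $O(r_i)$ of $x_i$ we have $r\asymp r_i$ and $\mathrm{inj}_M=o(r_i)$.*

*Proof.* Rescale so that $r_i=1$. Fix $D$ and take $K>1$ from (P2). Suppose $|\mathrm{Rm}|$ reaches $K$ within distance $D$ of $\tilde x_i$. Go to a nearest such point, and continue through its canonical neighborhood to the center $\tilde y_i$ of an $\varepsilon$-neck, of radius $a\asymp1$. This path has bounded length, and curvature is bounded on a definite neighborhood of it. By [CGT], $\mathrm{inj}_M(y_i)\to0$.

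So some $\sigma\ne1$ moves $\tilde y_i$ by $o(1)$. Since $\sigma$ has infinite order, some power moves $\tilde y_i$ by about $20a$. This power takes the central sphere to a disjoint parallel sphere in the neck. Each of the two spheres bounds a unique compact region of $\tilde M$. The regions are isometric and strictly nested, which is impossible.

Thus curvature is bounded at bounded distance. By [CGT] we get the claims about $r$ and $\mathrm{inj}_M$. By (P2) and Shi's estimates we get derivative bounds, and so a smooth limit. ∎

To record the hypothesis on a large ball, define, in the unscaled flow,
$$e(x,t)=\inf\{\epsilon>0:\ 1+\mathrm{inj}_M\le\epsilon r\ \text{ on }B(x,t,\sqrt t/\epsilon)\}.$$
Call a sequence *thin* if $e(x_i,t_i)\to0$. It remains thin if we move its points by $O(\sqrt{t_i})$.

By (P4) and Lemma 4.1, for fixed $w>0$ every sequence with $t_i\to\infty$ and $w\le\hat r\le1/2$ is thin. A diagonal argument gives a decreasing function $\omega(t)\to0$ such that
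$$e(x,t)\to0\ \text{ as }t\to\infty,\ \text{ uniformly on }\{\omega(t)\le\hat r\le\tfrac12\}.\tag{2}$$

For a thin sequence, the deck groups subconverge to a closed group $G$ of isometries of $N$, and the rescaled $M$ converges to $N/G$ [FY]. *The identity component of $G$ has unbounded orbits.* Indeed, at each point some deck transformation has displacement $o(1)$, and its powers carry the point out of every ball in steps of size $o(1)$.

Invariant objects can be transplanted from $N$ to $M$ in two ways.

- A smooth $G$-invariant function is a smooth limit of lifts of functions on balls in $M$. To construct them, transfer it by a Gromov–Hausdorff approximation and convolve on $\tilde M$ with a normalized radial kernel whose radius shrinks slowly.
- A closed $G$-invariant submanifold $Z$ with compact connected quotient is a smooth limit of preimages of closed connected submanifolds $Z_i\subset M$. To construct them, approximate $d(Z,\cdot)^2$ near $Z$ by functions $\phi_i$ as above. The eigenvalues of $\nabla^2\phi_i$ are close to $0$ or $2$. Let $Z_i$ be the set where $\nabla\phi_i$ is orthogonal to the eigenspaces of the second kind, and apply the implicit function theorem.

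**Lemma 4.2.** *For a thin sequence with $\hat r\to0$, the quotient $N/G$ is noncompact, and $N=\Sigma\times\mathbb R$ with $\Sigma$ a flat cylinder or a nonflat plane. If $N/G$ contains a line, then $N=S^1\times\mathbb R^2$.*

*Proof.* By Lemma 4.1 the good points are at distance $\gg r_i$, so $N/G$ is noncompact. By (P1), $N$ has $\sec\ge0$. By the definition of $r$, it is not $\mathbb R^3$.

A complete manifold with $\sec\ge0$ and no line has compact isometry group. So the splitting theorem gives $N=\Sigma\times\mathbb R$. The orientable surface $\Sigma$ is noncompact, since otherwise $G$ would act cocompactly. This leaves the two stated cases.

If $\Sigma$ is a nonflat plane, its isometry group is compact, so $G$ acts cocompactly on the $\mathbb R$ factor. Every line in $N$ then has bounded image in $N/G$. Since lines lift, $N/G$ contains no line. ∎

Write $\ell(x,t)=2\,\mathrm{inj}_{\tilde M}(\tilde x)$.

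**Lemma 4.3.** *Consider a thin sequence with $\hat r\to0$ and $N=S^1\times\mathbb R^2$. Within distance $o(\ell)$ of $x_i$ there is an embedded torus $T\subset M$ with the following properties.*

1. *It has diameter at most $\ell$ and is $(1+o(1))$-bilipschitz to a flat torus. For each fixed $D$, its $D\ell$-neighborhood is $(1+o(1))$-bilipschitz to $T\times[-D\ell,D\ell]$.*
2. *It bounds a $\pi_1$-injective solid torus, whose meridian is represented by a curve converging to the $S^1$ factor.*

*Proof.* The group $G$ acts on the factor $\mathbb R^2$. The action is not cocompact, and the identity component has unbounded orbits. So the identity component acts as the translations in one direction. Let $y$ be the perpendicular coordinate. Then $G$ either preserves $y$ or acts on it through a single reflection.

Let $Z$ be the level cylinder of $y$ through the base point in the first case, and the invariant level cylinder in the second. The surface $Z_i$ has curvature $o(\ell^{-2})$ and diameter at most $\ell$, so its Euler characteristic is zero. In the first case it is two-sided, and we put $T=Z_i$. In the second case it is a one-sided Klein bottle, and we let $T$ be the boundary of its $\ell$-neighborhood.

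In both cases $T$ is an almost flat torus. By uniformization and the equation for the conformal factor, it is $(1+o(1))$-bilipschitz to a flat one. The $S^1$ factor gives an almost geodesic loop in $T$. This loop is essential in $T$ by Gauss–Bonnet, and is contractible in $M$. A short noncontractible loop of $M$ can also be pushed into $T$. By (T), the torus $T$ bounds a $\pi_1$-injective solid torus, and the second case cannot occur. The product neighborhood is given by the normal exponential map. ∎

## 5. Tubes

Fix a small universal $\epsilon_0>0$. Call $(x,t)$ *cylindrical* if $(\tilde M,\ell^{-2}g(t),\tilde x)$ is $\epsilon_0$-close, in the pointed smooth sense, to $S^1\times\mathbb R^2$ with a circle of length one.

At such a point there is, up to orientation, a unique shortest geodesic loop $\gamma$ based at $\tilde x$. It is embedded, has length $\ell$, and depends smoothly on $(x,t)$. Let $A(x,t)$ be the least area of a disk spanning it. Then
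$$|\nabla A|\le2\ell,\qquad|\partial_t\log\ell|\le2\max_\gamma|\mathrm{Rm}|,\qquad\partial_tA\le\frac{3A}{4t}-\pi.\tag{3}$$

Indeed, by the Jacobi equation, $\gamma$ moves with speed at most $2$ when $x$ moves with unit speed. This gives the first inequality. The second is the first variation of length. When $t$ varies, $\gamma$ moves with speed $O(\ell^2|\nabla\mathrm{Ric}|)=O(\epsilon_0/\ell)$, and its one exterior angle is small. So the third follows from Lemma 3.1 with $m=0$. In integrated form it also holds across surgery times.

Put
$$q=\ell^2/\min(A,t).$$
An *$\eta$-tube point* is a cylindrical point with $q\le\eta$ and $e\le\eta$. For small $\eta$ such a point has $r=\ell/2$. A *tube sequence* is a sequence of $\eta_i$-tube points with $\eta_i\to0$.

**Lemma 5.1.** *A thin sequence with $\hat r\to0$ is a tube sequence if and only if its limits are $S^1\times\mathbb R^2$.*

*Proof.* For a tube sequence, the limit of the loops $\gamma$ is noncontractible in $N$, since otherwise $A=O(\ell^2)$. Now apply Lemma 4.2.

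Conversely, suppose $N=S^1\times\mathbb R^2$. A minimizing disk spanning $\gamma$ must leave every ball of radius $O(\ell)$. By the monotonicity formula, $A/\ell^2\to\infty$. ∎

It follows that, for some $\eta_0>0$, every $\eta_0$-tube point is cylindrical with precision $\epsilon_0/2$. Near such a point $r>1$, so there are no surgery caps, and the flow extends smoothly backward in time. We obtain a **continuation principle**: *on a path starting at an $\eta_0$-tube point, in space or backward in time, points remain cylindrical as long as $q\le\eta_0$ and $e\le\eta_0$.*

**Lemma 5.2.** *Let $(x_i,t_i)$ be a tube sequence, and put $\lambda^2=\min(A(x_i,t_i),t_i)$. If $d(x_i,y_i)=O(\lambda)$, then $(y_i,t_i)$ is a tube sequence and $A(y_i,t_i)=A(x_i,t_i)+o(\lambda^2)$.*

*Proof.* Suppose $d(x,y)\le D\lambda$, and fix a small $\beta>0$. Follow a minimizing geodesic from $x$ to $y$ for as long as its points are cylindrical with $\ell\le\beta\lambda$. These points are thin. By (3), $A$ changes by at most $2D\beta\lambda^2$, so $q\le2\beta^2$.

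By the continuation principle, we can only be stopped at a point where $\ell=\beta\lambda$. Lemma 4.1, applied at that point, would give $r(x)\asymp\lambda$. But $\ell(x)=o(\lambda)$. So we reach $y$, and $\beta$ was arbitrary. ∎

The next estimate is the central one.

**Proposition 5.3.** *For every $\epsilon>0$ there are $\eta>0$ and $K<\infty$ with the following property. Let $0\le\lambda^2\le t/2$. Suppose that for all $s\in[t-\lambda^2,t]$ the point $(x,s)$ is an $\eta$-tube point with $A(x,s)\ge\lambda^2$. Then, with $\ell=\ell(x,t)$,*
$$|\mathrm{Rm}|\le\frac{\epsilon}{\lambda^2+\ell^2}+\frac Kt\qquad\text{on }B(x,t,\ell).$$

*Proof.* Take counterexamples with $\eta\to0$ and $K\to\infty$, and points $y_0$ where $Q_0=|\mathrm{Rm}|(y_0,t)$ violates the bound. Then $tQ_0\to\infty$. Lemma 5.1 gives $\ell^2Q_0\to0$, so $\ell=o(\lambda)$. Rescale so that $\lambda=1$. Then $Q_0\ge\epsilon/2$.

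By Lemma 5.2, points at bounded distance from $x$, at times in $[t-1,t]$, form tube sequences. In particular they avoid surgeries.

*Step 1: a ball with positive scalar curvature.* Put $a=\sqrt\epsilon/4$. Start with $(y,s)=(y_0,t)$, and write $Q=|\mathrm{Rm}|(y,s)$. If the set
$$\{(y',s'):\ s-a^2/Q\le s'\le s,\ \ d_{s'}(x,y')\le d_s(x,y)+aQ^{-1/2}\}$$
contains a point with $|\mathrm{Rm}|>4Q$, replace $(y,s)$ by that point and repeat. Summing geometric series shows that we stay within distance $2$ of $x$ and at times in $[t-1,t]$. For each $i$ curvature is bounded there, so the process stops.

For the final point, $|\mathrm{Rm}|\le4Q$ on the displayed set. The distance estimate [Pe1, 8.3(b)] gives $\partial_{s'}d_{s'}(x,\cdot)\ge-C(\epsilon)\sqrt Q$ at points at least $aQ^{-1/2}/4$ inside it. So the set contains a backward parabolic neighborhood of $(y,s)$ of size $c(\epsilon)Q^{-1/2}$.

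From now on work at time $s$, rescaled so that $Q=1$. By Shi's estimates and (P1), there is a small fixed $c>0$ with
$$R\ge c\ \text{ on }B(y,c),\qquad R\ge-o(1)\ \text{ on }M.\tag{4}$$
By Lemma 5.1, $\ell(y)\to0$. So Lemma 4.3 gives a separating torus $T$ inside $B(y,o(1))$.

*Step 2: both sides of $T$ are deep.* Let $p$ be a farthest point from $T$ on one side, and suppose $d(p,T)$ stays bounded. Then the points $p$ form a tube sequence, with separating tori $T_p$.

The product neighborhood of $T$ gives $d(p,T)\gg\ell(y)$. Lemma 4.1 then gives $d(p,T)\gg\ell(p)$. So $T$ lies on one side of $T_p$. A point at distance $5\ell(p)$ from $T_p$ on the other side is farther from $T$ than $p$ is, a contradiction.

Thus, for every fixed $D$, both sides contain points at distance $2D$ from $T$. At these points $r\to0$ by Lemma 4.1. Since they are thin, they lie on noncontractible loops of length $o(1)$.

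*Step 3: a $\mu$-bubble.* Choose an even bump function $\beta$ supported in $[-c/2,c/2]$, with $0\le\beta\le c/8$ and $\beta(0)>0$. The solution of
$$H'=H^2/8+\beta,\qquad H(0)=0$$
is odd and increasing, and blows up at finite points $\pm D$.

Let $u$ be a close smooth approximation of the signed distance to $T$, with $|\nabla u|\le2$ and with $\pm D$ as regular values. On $\{|u|<D\}$, the function $h=H(u)$ satisfies
$$R+h^2-2|\nabla h|\ge R+\tfrac12H(u)^2-4\beta(u).$$
By (4), the right side is at least $c/2$ where $|u|\le c/2$. Elsewhere it is at least $\frac12H(c/2)^2-o(1)>0$.

By (B), finitely many disjoint spheres separate the two noncontractible loops of Step 2. But each sphere bounds a ball. The complement of these balls is connected and contains both loops. This is a contradiction. ∎

## 6. Meridian disks have area $O(t)$

In §§6 and 7, assume that $M$ is not finitely covered by a torus bundle. Fix a triangulation of $M$ with 2-skeleton $V$, and a reference metric. Constants in this section depend only on these choices.

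**Lemma 6.1.** *Give $M$ any metric. Let $S$ be a $\pi_1$-injective solid torus whose boundary is 2-bilipschitz to a flat torus. Let $f:V\to M$ be piecewise smooth, homotopic to the inclusion, and transverse to $\partial S$. Put*
$$m=\mathrm{area}(f)+\mathrm{length}(f|_{f^{-1}(\partial S)}).$$
*Then some essential loop in $\partial S$ of length at most $Cm$ bounds a disk in $S$ of area at most $C(m+m^2)$.*

*Proof.* Let $\tilde S\cong D^2\times\mathbb R$ be a lift of $S$, with stabilizer $\langle\sigma\rangle$. Let $\tilde f:\tilde V\to\tilde M$ be the lift at bounded distance from the inclusion.

Give each face of $\tilde V$ a weight: the area of its part mapped into $\tilde S$, plus the length of its part mapped into $\partial\tilde S$. The weights are $\sigma$-invariant. Since the lifts of $S$ are disjoint, their sum over all $\langle\sigma\rangle$-orbits is at most $m$.

Use (K)(a) to identify $\tilde M$ with a Hadamard manifold of bounded geometry. Balls and spheres will refer to this metric, and are centered at a point $o$ on the core of $\tilde S$. By (K)(b), each $\langle\sigma\rangle$-orbit has at most $CL$ faces in the ball of radius $3L$, for $L\ge1$. So this ball has weight at most $CLm$. By averaging, for large $L$ some sphere of radius in $[L,2L]$ has weight at most $Cm$ in a neighborhood of fixed width.

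Spheres of radius at least one are convex, with uniformly bounded second fundamental form. So they can be triangulated with a fixed small mesh and with boundedly many triangles meeting each unit ball. Simplicial approximation moves our sphere a bounded distance, to a map $\varphi:S^2\to\tilde V$ covering each face at most $C$ times. Hence $\psi=\tilde f\circ\varphi$ has area at most $Cm$ inside $\tilde S$, and meets $\partial\tilde S$ in closed curves of total length at most $Cm$.

One of these curves is essential in $\partial\tilde S$. Indeed, for large $L$ the map $\psi$ misses a meridian disk through $o$ and has winding number $\pm1$ about $o$. So it has intersection number $\pm1$ with one half of the core. Each component of $\psi^{-1}(\tilde S)$ maps into one half of $\tilde S$. If its boundary curves are all inessential, its intersection number with the core is zero.

Take an essential curve that is innermost in $S^2$. Take the adjacent component of $S^2\setminus\psi^{-1}(\partial\tilde S)$ on its inner side. The other boundary curves of this component are inessential. By the planar isoperimetric inequality, they can be capped off in $\partial\tilde S$ with total area at most $Cm^2$.

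The resulting disk lies on one side of $\partial\tilde S$. Its boundary links the core, so that side is $\tilde S$. Project it to $M$. ∎

**Proposition 6.2.** *There is $C_M<\infty$ such that every tube sequence satisfies $\limsup A(x_i,t_i)/t_i\le C_M$.*

*Proof.* Rescale so that $t_i=1$. We may assume $A(x)\ge1$. By Lemma 5.2, points at bounded distance from $x$ form tube sequences, on which $A=A(x)+o(1)$. By Proposition 3.2, the inclusion of $V$ is homotopic to a map $f$ of area at most $C$.

Take a minimizing segment of length one from $x$ toward a good point. By Vitali's covering lemma it contains points $y_j$ such that the balls $B(y_j,3\ell(y_j))$ are disjoint and $\sum\ell(y_j)\ge1/18$. For one of these points, call it $y$, the map $f$ has area at most $C\ell(y)$ in the ball.

Apply the coarea formula to the tori parallel to the torus of Lemma 4.3 at $y$. One of them, $T$, is transverse to $f$ and meets it in length at most $C$. By Lemma 6.1, the solid torus $S$ bounded by $T$ contains an essential disk whose area and boundary length are at most $C$.

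The boundary of this disk may be a multiple of the meridian. To correct this, attach the product $T\times[0,1]$ to $S$, smooth the metric near $T\times\{0\}$ by a 2-bilipschitz change, and extend the disk vertically. By (MY), there is an embedded minimal essential disk of area at most $C$, orthogonal to the boundary. Its boundary is simple, so it is a meridian.

Above height $1/2$, the height function is harmonic on this disk. Its flux through each level equals the boundary length. So the boundary length is at most twice the area.

Collapse the collar. We obtain a meridian of length at most $C$ that bounds a disk of area at most $C$. By the isoperimetric inequality in the plane covering $T$, it is homotopic, through area at most $C$, to the short meridian of Lemma 4.3. The latter is homotopic to the projection of $\gamma$ through area $O(\ell^2)$. Hence $A(y)\le C$, and $A(x)\le C+o(1)$. ∎

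## 7. Proof of (1) when $M$ is not covered by a torus bundle

Suppose $t_i\to\infty$ and $\hat r(z_i,t_i)\to0$. Fix $\Lambda$ with $4\pi(\Lambda^{1/4}-1)>C_M$. Choose $w_i\to0$ so slowly that $\hat r(z_i,t_i)=o(w_i)$ and $w_i^2\ge\omega(t_i/\Lambda)$.

On a minimizing geodesic from a good point to $z_i$, choose $x_i$ with $\hat r(x_i,t_i)=w_i$. This sequence is thin by (2). By Lemma 4.1, both ends of the geodesic are at distance $\gg r(x_i,t_i)$, so $N/G$ contains a line. By Lemmas 4.2 and 5.1, $(x_i,t_i)$ is a tube sequence.

Keep $x=x_i$ fixed and go backward in time. Rescale so that $t_i=1$, and write
$$A(s)=A(x,s),\qquad b(s)=\ell(x,s)^2,\qquad b_1=b(1)=4w_i^2.$$
Take $\eta\le\eta_0$ from Proposition 5.3 with $\epsilon=1/256$. Suppose that $s_0\ge1/\Lambda$ and
$$(x,s)\text{ is an }\eta\text{-tube point and }b(s)\ge b_1^2\quad\text{for all }s\in[s_0,1].\tag{5}$$
We show that these conditions hold at $s_0$ with room to spare. Constants below are independent of $i$ and $s_0$.

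Integrating the last inequality in (3) gives
$$A(s)\ \ge\ s^{3/4}A(1)+4\pi(s^{3/4}-s)\ \ge\ \tfrac12\min\big(A(1)+1-s,\ s\big).\tag{6}$$
For the second inequality, treat $s\ge1/2$ and $s\le1/2$ separately.

Let $d(s)=\min(s-s_0,1-s)$. By (6), Proposition 5.3 applies at time $s$ with $\lambda^2=\frac14\min(d,s)$. Together with (3), it gives
$$\frac{|b'|}{b}\le\frac1{16(b+d)}+C.\tag{7}$$
In particular $|b'|\le\frac1{16}+Cb$. Put $b_*=\min(b(s_0),b_1)$. Integrating from the nearer endpoint gives $b\ge e^{-C}b_*-d/16$, so $b+d\ge e^{-C}b_*+d/2$. Insert this in (7) and integrate over $[s_0,1]$:
$$\Big|\log\frac{b(s_0)}{b_1}\Big|\le\frac14\log\Big(1+\frac{1-s_0}{b_*}\Big)+C.$$
Considering the two possible values of $b_*$, we conclude that
$$c\,b_1^{4/3}\le b(s_0)\le C\,b_1^{3/4}(b_1+1-s_0)^{1/4}.$$

Since $b_1=o(\min(A(1),1))$, the upper bound and (6) give $q(x,s_0)\to0$. The lower bound gives $b(s_0)\gg b_1^2$. Finally, at any time in $[1/\Lambda,1]$ when $x$ is cylindrical with $q\le\eta$ and $b\ge b_1^2$, we have $\omega(t_i/\Lambda)\le\hat r\le1/2$. So $e\to0$ there, by (2).

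All of this is uniform in $s_0$, and going backward $A$ can only jump up. By the continuation principle, (5) holds with $s_0=1/\Lambda$ for large $i$. Moreover, $(x_i,t_i/\Lambda)$ is a tube sequence. But (6) gives
$$\frac{A(1/\Lambda)}{1/\Lambda}\ge4\pi(\Lambda^{1/4}-1)>C_M,$$
which contradicts Proposition 6.2. ∎

## 8. Proof of (1) for torus bundles

Passing to a finite cover of the flow does not change $r$, so assume that $M$ is an orientable torus bundle. Since $\Gamma$ is solvable, the situation of (P4) cannot occur. Hence, for fixed $w>0$, every sequence with $t_i\to\infty$ and $\hat r\ge w$ is thin.

**Step 1. For such a sequence, $\dim N/G\le1$.**

Let $V$ be the 2-skeleton of a triangulation. A map $V\to M$ homotopic to the inclusion meets every noncontractible embedded loop. Otherwise, extend it to a map homotopic to the identity and transverse to the loop, and lift to $\tilde M$. The loop lifts to a proper line whose preimage consists of circles inside open 3-simplices. Each circle maps to the line with degree zero, whereas the lifted map is proper of degree one.

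For an odd prime $n$, multiplication by $n$ on the fibers is a covering $\pi_n:M\to M$ of degree $n^2$. Its monodromy along any loop is an affine map of $\mathbb F_n^2$ with linear part in $SL_2(\mathbb F_n)$. Such a map is unipotent or conjugate to its linear part, so it has order at most $2n$. Thus the preimage of an embedded loop has at least $n/2$ components.

It follows that every $f$ homotopic to $\pi_n|_V$ takes at least $n/2$ points to each noncontractible embedded loop. By Proposition 3.2, for large $t$ there is such an $f$ of area at most $Ct$, with $C$ independent of $n$.

The orbits of $G$ have positive dimension. Suppose $\dim N/G=2$, and transplant coordinates near a regular point of $N/G$. We obtain an open set in $M$ that is a circle bundle over a Euclidean disk of radius $c\sqrt{t_i}$, with 2-Lipschitz projection. It contains a short noncontractible loop, so its fibers are noncontractible. The area formula gives $\mathrm{area}(f)\ge n\pi c^2t_i/8$. For large $n$ this is a contradiction.

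**Step 2. If (1) fails, every good point lies in a solid torus bounded by a torus as in Lemma 4.3.**

Suppose $\hat r(z_i,t_i)\to0$, and work at the times $t_i$. By Lemma 4.1, the quotients in Step 1 are noncompact, so each is a line or a ray. By a diagonal argument, choose $w_i\to0$ with $\hat r(z_i,t_i)=o(w_i)$, so that every sequence with $\hat r\ge w_i^2$ is thin and has $N/G$ a line or a ray.

For these sequences, transplant the orbits of $G$. An orbit over an interior point gives a two-sided surface of bounded curvature and diameter $o(1)$, hence a torus. Call it a *section*. It contains a noncontractible loop. Sections at bounded rescaled distance are isotopic, since in the same limit they are small graphs over parallel surfaces.

The orbit over the end of a ray gives a circle or a one-sided Klein bottle. The corresponding end of $M$ is a solid torus or a twisted interval bundle. These descriptions hold uniformly on $\{\hat r\ge w_i^2\}$.

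Let $p$ be a good point. Follow a minimizing geodesic from $p$ toward $z_i$ until $\hat r$ first equals $w_i$. As in §7, the limit there is $S^1\times\mathbb R^2$, so the section there is compressible by Lemma 4.3. The sections along the geodesic are isotopic. By (T), a section near $p$ bounds a solid torus $S$.

Enlarge $S$ by repeatedly moving its boundary outward a distance $r$, to a new section. By (T), the outer side never closes up at the end of a ray. So we can continue as long as $\hat r\ge w_i$ on the boundary. After boundedly many steps, $p$ lies in the interior of $S$.

For fixed $i$, each step adds a definite volume. So eventually the boundary leaves $\{\hat r\ge w_i\}$, at a place where $\hat r\asymp w_i$. There the inner side contains the distant point $p$, and the outer side does not close up. So $N/G$ is a line, and Lemmas 4.2 and 4.3 apply.

**Step 3. A contradiction to (G).**

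Cover the compact set of good points by the interiors of finitely many such solid tori $S_j$, with none redundant. Let $\ell_j$ be the value of $\ell$ at a point of $\partial S_j$.

If another boundary came within distance $O(\ell_j)$ of $\partial S_j$, the two would be parallel sections in a region without good points. The two solid tori would then contain the same good points, making one redundant. So the boundaries have disjoint collars of widths $\ell_j$. No two $S_j$ are nested, and by (T) no two cover $M$. Hence they are disjoint.

The limit at $\partial S_j$ is flat, so $\ell_j=o(\rho)$. Thus $\rho$ is almost equal to a constant $\rho_j$ on the collar. By Lemma 4.3, $S_j$ carries a flat metric $g_j$ whose boundary metric is $(1+o(1))$-bilipschitz to the given one. It is the quotient of a round solid cylinder, of circumference $(1+o(1))\ell_j$, by a screw motion.

Choose a smooth metric $g'$ on $M$ that is 2-bilipschitz to $\rho_j^{-2}g_j$ on each $S_j$, and to $\rho^{-2}g$ elsewhere. In $(\tilde M,g')$ the following hold, with universal constants.

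- Every point is within distance $o(1)$ of the complement of the lifted solid tori.
- A path with endpoints in that complement can be pushed into it, increasing its length by a bounded factor.
- The volume of a solid cylinder lying radially beneath part of its boundary is at most a bounded multiple of the volume of the outer collar above that part.

So, for a universal $a>0$, every $g'$-ball of radius $a$ has volume at most
$$C\rho(x)^{-3}\operatorname{vol}\tilde B(x,t_i,\rho(x))$$
for some $x$ outside the solid tori. Such an $x$ is not good, so by (P3) this is at most $Cv$. Since $v$ was chosen small, this contradicts (G).

This proves (1) in all cases, and with it the Theorem. ∎

## References

[B0] R. Bamler, Long-time behavior of 3-dimensional Ricci flow: introduction, *Geom. Topol.* 22 (2018), 757–774.

[BA–BD] R. Bamler, Long-time behavior of 3-dimensional Ricci flow, parts A–D, *Geom. Topol.* 22 (2018), 775–1068; arXiv:1411.6655, 1411.6649, 1411.6647, 1411.6642.

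[CGT] J. Cheeger, M. Gromov, M. Taylor, Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds, *J. Differential Geom.* 17 (1982).

[CL] O. Chodosh, C. Li, Generalized soap bubbles and the topology of manifolds with positive scalar curvature, *Ann. of Math.* 199 (2024).

[FY] K. Fukaya, T. Yamaguchi, The fundamental groups of almost nonnegatively curved manifolds, *Ann. of Math.* 136 (1992).

[Gu] L. Guth, Volumes of balls in large Riemannian manifolds, *Ann. of Math.* 173 (2011).

[Ha] R. Hamilton, Non-singular solutions of the Ricci flow on three-manifolds, *Comm. Anal. Geom.* 7 (1999).

[Hat] A. Hatcher, *Notes on basic 3-manifold topology*.

[He] J. Hempel, Residual finiteness for 3-manifolds, in *Combinatorial group theory and topology*, Ann. of Math. Stud. 111 (1987).

[HH] E. Heinz, S. Hildebrandt, Some remarks on minimal surfaces in Riemannian manifolds, *Comm. Pure Appl. Math.* 23 (1970).

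[KaL] M. Kapovich, B. Leeb, 3-manifold groups and nonpositive curvature, *Geom. Funct. Anal.* 8 (1998), 841–852.

[KL] B. Kleiner, J. Lott, Notes on Perelman's papers, *Geom. Topol.* 12 (2008).

[Le] B. Leeb, 3-manifolds with(out) metrics of nonpositive curvature, *Invent. Math.* 122 (1995).

[Lo] J. Lott, Under Ricci flow, a 3-torus goes flat, arXiv:2608.30027.

[LS] J. Lott, N. Šešum, Ricci flow on three-dimensional manifolds with symmetry, *Comment. Math. Helv.* 89 (2014).

[Mo] C. Morrey, The problem of Plateau on a Riemannian manifold, *Ann. of Math.* 49 (1948).

[MT] J. Morgan, G. Tian, *Ricci flow and the Poincaré conjecture*, AMS, 2007; correction to Section 19.2, arXiv:1512.00699.

[MY] W. Meeks, S.-T. Yau, Topology of three-dimensional manifolds and the embedding problems in minimal surface theory, *Ann. of Math.* 112 (1980).

[Pe1] G. Perelman, The entropy formula for the Ricci flow and its geometric applications, arXiv:math/0211159.

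[Pe2] G. Perelman, Ricci flow with surgery on three-manifolds, arXiv:math/0303109.

[Pe3] G. Perelman, Finite extinction time for the solutions to the Ricci flow on certain three-manifolds, arXiv:math/0307245.
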